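\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\calO}{\mathcal O}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calW}{\mathcal W}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sec}{\operatorname{Sec}}

\begin{document}
\title[A zero-one law over complex function fields]{A zero-one law for universal-existential formulas over complex function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a complex curve. We prove that no nontrivial valuation ring of $K$ is defined by a universal-existential or an existential-universal formula, and that the same is true of $\CC[t]$ in $\CC(t)$. The geometric input is a converse to the Graber--Harris--Starr theorem for the $K$-points of an arbitrary rationally connected variety.
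\end{abstract}

\maketitle

\section{Introduction}
\noindent All fields have characteristic zero. Formulas are in the language of rings and may contain parameters.\\

The undecidability of a field is usually proved by defining in it a ring of integers or a valuation. Julia Robinson \cite{rob} defined $\Z$ in $\Q$ in 1949, and Rumely \cite{rum} treated all global fields. Poonen \cite{poo} later found a universal-existential definition of $\Z$ in $\Q$, and Koenigsmann \cite{koe} a universal one. For $\CC(t)$, it is a long-standing question whether $\CC[t]$ or the local ring at a point is definable. By the method of Denef \cite{den}, either would make the theory of $\CC(t)$ undecidable, and the decidability of this theory is open (see \cite{sca}).

In this paper we answer the definability question for formulas with two blocks of quantifiers, of any length. An \emph{$\forall\exists$-formula} has the form $\forall z\,\exists w\,\theta$, where $z,w$ are tuples and $\theta$ is quantifier free. Its negation is an \emph{$\exists\forall$-formula}.

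\begin{theorem}\label{main}
Let $K$ be the function field of a complex curve. The only $\CC$-subalgebras of $K$ defined by Boolean combinations of $\forall\exists$-formulas are $\CC$ and $K$. No nontrivial valuation ring of $K$ has such a definition. In particular, $\CC[t]$ is neither $\forall\exists$-definable nor $\exists\forall$-definable in $\CC(t)$.
\end{theorem}

This is a consequence of a zero-one law:

\begin{theorem}\label{zeroone}
Let $D\subset K$ be defined by a Boolean combination of $\forall\exists$-formulas. After possibly replacing $D$ by its complement, the following holds. For every nonconstant $s\in K$ there is an $n_0$ such that, for all $n\ge n_0$ and all $\psi\in\mathrm{PGL}_2(K)$, we have $\psi(p(s))\in D$ for a very general complex polynomial $p$ of degree $n$.
\end{theorem}

We do not treat three or more blocks of quantifiers. The unrestricted definability question therefore remains open.

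The proof rests on a uniform version of the following statement.

\begin{theorem}\label{converse}
Let $X$ be a rationally connected variety over $K$ and let $f:V\to X$ be a morphism of finite type, not necessarily proper. If $f(V(K))$ contains all $K$-points of a dense open subset of $X$, then the generic fiber of $f$ contains a rationally connected subvariety defined over $K(X)$.
\end{theorem}

\subsection{Ideas of proof}
By Graber--Harris--Starr, a variety over a subfield $F\subset K$ has a $K$-point as soon as it contains a rationally connected $F$-subvariety. We call $F$ \emph{$m$-closed} if this is the only way in which an $F$-variety of dimension at most $m$ acquires a $K$-point. Existential formulas with $m$ quantifiers and parameters in such a field are decided by the isomorphism class of the field.

Suppose that a very general polynomial satisfies an $\exists\forall$-formula. We show that, after adjoining constants, any witness generates a rationally connected extension. To move the witness to another element without losing the universal condition, we need:

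\begin{theorem}[See Proposition \ref{extend}]
If $F\subset K$ is countable and $m$-closed, then every rationally connected extension of $F$ has an $F$-embedding in $K$ with $m$-closed image.
\end{theorem}

Geometrically, we must find a family of sections of a rationally connected fibration $X\to\PP^1$ which does not lift to any nontrivial $W\to X$ with non-uniruled fibers. The difficulty is that $W$ is chosen after the family, and only its dimension is bounded. Counting parameters shows that $K_{W/X}$ has small degree on a lifted section. On the other hand, the minimal model program bounds the positivity of $K_{W/X}$ over a rational curve of $X$ from below, independently of $W$. We carry this bound to the lifted section through direct images of pluricanonical sheaves, using a multiplicity estimate which is also independent of $W$ (Lemma \ref{mult}).

\subsection{Previous work}
The closest result is due to Koll\'ar \cite{kol08}, who used deformations of sections to show that $\CC[t]$ is not existentially definable in $\CC(t)$. He conjectured that an existential set containing the general polynomials of infinitely many degrees is cofinite. The polynomial case of Proposition \ref{generic} below is a statement of this kind. The second block of quantifiers is what forces us to work with arbitrary rationally connected varieties. In the opposite direction, Conant--Freitag--Terry--Ye \cite{cfty} and Dembner--Franklin \cite{df} recently showed that $\CC(t)$ is unstable.

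The original converse theorem is due to Graber, Harris, Mazur and Starr \cite{ghms}. It concerns proper morphisms and tests them on curves of unrestricted genus. In Theorem \ref{converse} the curve is fixed, and the morphism cannot be assumed proper because formulas contain inequations.

We have borrowed several ideas. Pseudoeffective thresholds are used to control families of sections in \cite{lrt}, and are studied through Mori fiber spaces and ACC in \cite{dhp}. Counting jets along a curve with ample normal bundle is the method of \cite{bm}. Lemma \ref{combs}(b) is a Lefschetz property in the spirit of \cite{kol00}. The passage to logic is modeled on the rigid and safe extensions of Shelah and Spencer \cite{ss}.

\subsection*{Outline}
\begin{itemize}
\item[Sec.~2] Definitions, quoted results, and deformations of sections.
\item[Sec.~3] We bound the canonical class of a non-uniruled fibration over a line.
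\item[Sec.~4] We construct the test families and state the main proposition. We prove it for polynomials and for finite covers.
\item[Sec.~5] We prove it for fibers of positive dimension.
\item[Sec.~6] We deduce the theorems by reducing to non-uniruled extensions.
\end{itemize}

\section{Preliminaries and Notation}

\subsection{Rationally connected extensions}
A variety is \emph{rationally connected} (RC) if it is geometrically integral and its smooth projective models are geometrically rationally connected. A point is RC and is not uniruled. Smooth projective RC varieties over an algebraically closed field are simply connected \cite[Corollary 4.18]{deb}.

\begin{defn}
A finitely generated extension $E/F$ is \textbf{RC} if $E$ is the function field of an RC variety over $F$. It is \textbf{non-uniruled} if the geometric components of a model are not uniruled; this includes finite extensions. A \textbf{pseudo-point} of a scheme of finite type, or a constructible set, over $F$ is a point with values in an RC extension of $F$.
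\end{defn}

\begin{theorem}[{\cite{ghs}, \cite[IV.5, IV.6.10]{kol96}}]\label{ghs} \
\begin{enumerate}
\item[(a)] A tower of RC extensions is RC. If $E/F$ is RC and $F\subset E'\subset E$, then $E'/F$ is RC.
\item[(b)] Every finitely generated $E/F$ has an intermediate field $E'$ with $E/E'$ RC and $E'/F$ non-uniruled.
\item[(c)] A projective fibration over a complex curve with RC general fiber has a section through any point of a smooth fiber. Hence if $F\subset K$, an $F$-scheme with a pseudo-point has a $K$-point.
\end{enumerate}
\end{theorem}

We use Mori's \emph{bend-and-break} in the following form \cite[II.5]{kol96}. Let $\pi:W\to Y$ be a morphism of projective varieties, and let $c_s:C\to W$ be a nonconstant irreducible family of maps from a smooth curve. Suppose that $\pi\circ c_s$ and the image $w=c_s(o)$ of some point $o$ do not depend on $s$. Then $w$ lies on a rational curve contracted by $\pi$.

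\begin{lemma}\label{rigid}
Let $Z$ be a geometrically integral $F$-variety and $F'/F$ a field extension. Let $E\subset F'(Z)$ be a non-uniruled extension of $F(Z)$ of transcendence degree $r$. Then $E\subset F_1(Z)$ for a finitely generated $F_1/F$ inside $F'$ with $\trdeg(F_1/F)\le r$.
\end{lemma}

\begin{proof}
The inclusion is a rational section, defined over $F'$, of a projective model $W\to Z$ of $E$. Let $F_1=F(S)$ be its field of definition. Then $S$ parametrizes distinct rational sections, and $S\times Z\dashrightarrow W$ is dominant. If $\dim S>r$, a one-parameter family of these sections passes through a geometric generic point $w$ of $W$. Restrict them to a general curve of $Z$ through the image of $w$. Bend-and-break gives a rational curve through $w$ in its fiber, a contradiction.
\end{proof}

\subsection{Direct images}

\begin{theorem}\label{wp}
Let $\pi:W\to Y$ be a surjective morphism of smooth projective varieties and let $H$ be very ample on $Y$. Let $(W,\Delta)$ be log canonical with $\ell(K_W+\Delta)$ Cartier.
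\begin{enumerate}
\item[(a)] {\rm(\cite{vie}, \cite[Theorem 4.13]{cam}, \cite[Theorem 1.1]{fuj})} The sheaf $\calE=\pi_*\calO(\ell(K_{W/Y}+\Delta))$ is weakly positive: for each $\alpha>0$ there is $\beta>0$ such that $(S^{\alpha\beta}\calE)^{\vee\vee}(\beta H)$ is generically globally generated. In particular $\det\calE$ is pseudoeffective, and $\calE$ is globally generated if $Y=\PP^1$.
\item[(b)] {\rm(\cite[Variant 1.6]{ps})} The sheaf $\pi_*\calO(\ell(K_W+\Delta))\otimes\calO(\ell(\dim Y+1)H)$ is globally generated.
\end{enumerate}
\end{theorem}

\subsection{Sections}
A \emph{constant field} is a countable algebraically closed subfield of $\CC$. The letters $k,k',k_1$ always denote constant fields.

Let $k(t)\subset E\subset\CC(t)$ be finitely generated over $k$, with $e=\trdeg(E/k(t))\ge1$. A \emph{model} of $E$ is a smooth projective $k$-variety $W$ with function field $E$ on which $t:W\to\PP^1$ is a morphism. Its generic fiber is geometrically integral, since $k(t)$ is algebraically closed in $\CC(t)$.

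The inclusion $E\subset\CC(t)$ is a section $c:\PP^1_\CC\to W_\CC$ which lies in no proper $k$-subvariety. Thus $D\cdot c\ge0$ for every pseudoeffective divisor $D$. We write $c$ for this section on every model, and $N$ for its normal bundle. Let $\Sec(W)$ be the scheme of sections. We write $\dim_kc$ for the dimension of the $k$-closure of $[c]$ in $\Sec(W)$.

This closure sweeps out $W$, so $N$ is globally generated and
\begin{equation}\label{dim}
\dim_kc\le h^0(N)=e-K_{W/\PP^1}\cdot c .
\end{equation}
We call $c$ \emph{generic} if it is a generic point of $\Sec(W)$ over $k$. Then equality holds in \eqref{dim}. Since the evaluation map is smooth along $c$, a generic section avoids every closed $k$-subset of codimension two, and meets every reduced $k$-divisor transversally \cite[II.3]{kol96}.

\begin{defn}
The field $E$ is \textbf{$q$-independent} over $k$ if it is algebraically independent over $k$ from every $k'$ with $\trdeg(k'/k)\le q$. This property passes to subfields.
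\end{defn}

\begin{lemma}\label{sections} \
\begin{enumerate}
\item[(a)] If $E$ is $q$-independent, then on every model all summands of $N$ have degree at least $\lfloor q/e\rfloor$.
\item[(b)] If $E$ is $e$-independent, then $E/k(t)$ is RC.
\item[(c)] If all summands of $N$ have degree at least $\mu>0$, then $Q^{e+1}\le (Q\cdot c)^{e+1}/\mu^e$ for every nef $\Q$-divisor $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $j=\lfloor q/e\rfloor$ and choose distinct $t_1,\dots,t_j\in k$. The points $c(t_i)$ are defined over some $k'$ with $\trdeg(k'/k)\le q$. The $k'$-closure of $[c]$ therefore sweeps out $W$, and it consists of sections through these points. So $N(-j)$ is globally generated.

(b) Take $E'$ as in Theorem \ref{ghs}(b). By Lemma \ref{rigid}, $E'\subset k'(t)$ with $\trdeg(k'/k)\le e$. By independence $E'$ is algebraic over $k(t)$, hence equal to it.

(c) Filtering by the order of vanishing along $c$ gives
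$$h^0(\ell Q)\le\sum_{i\ge0}h^0\big(S^iN^\vee(\ell Q\cdot c)\big)\le\sum_{i\ge0}\binom{i+e-1}{e-1}\max(0,\ell Q\cdot c-i\mu+1).$$
Now let $\ell\to\infty$.
\end{proof}

\subsection{Notation} We denote by $\Phi$ the class of a fiber of $t$. Pullbacks of divisors are usually left implicit. A rational curve is \emph{very free} if the pullback of the tangent bundle to it is ample.

\section{Positivity of the canonical class over a line}
In this section varieties are complex. Our goal is the following bound, in which only the dimension matters.

\begin{prop}\label{gap}
For each $e\ge1$ there is a rational $\epsilon\in(0,1)$ with the following property. Let $f:W\to\PP^1$ be a surjective morphism from a smooth projective variety of dimension at most $e$. Assume that no component of the general fiber $F$ is uniruled, and that $W$ is not birational over $\PP^1$ to a product $T\times\PP^1$. Then:
\begin{enumerate}
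\item[(a)] $K_W+F$ is pseudoeffective;
\item[(b)] if $G=f^{-1}(\infty)_{\mathrm{red}}$ has simple normal crossings, then $K_W+G+(1-\epsilon)F$ is pseudoeffective.
\end{enumerate}
\end{prop}

We will use two theorems of Hacon, McKernan and Xu \cite[Theorems 1.1 and 1.5]{hmx}. In fixed dimension, and for coefficients in a fixed DCC set, log canonical thresholds satisfy the ACC, and only finitely many coefficients occur in projective log canonical pairs with $K+\Delta\equiv0$.

\begin{proof}
By these theorems we can choose $\epsilon$ so that, in dimension at most $e$, the interval $[1-\epsilon,1)$ contains neither of the following:
\begin{itemize}
\item the log canonical threshold of a reduced divisor with respect to a log canonical pair with reduced boundary;
\item a number $s$ for which there is a projective log canonical pair with $K+\Delta_1+s\Delta_2\equiv0$, where $\Delta_1+\Delta_2$ is reduced and $\Delta_2\ne0$.
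\end{itemize}

Suppose that one of the two divisors is not pseudoeffective. Its minimal model program ends with a $\Q$-factorial Mori fiber space $W'\to T$ \cite[Corollary 1.3.3]{bchm}. Let $M$ be its general fiber, and let $F',G'$ be the transforms of $F,G$. If $F'$ were numerically trivial over $T$, then $f$ would be constant on the uniruled variety $M$, which is impossible. So $F'$ is ample over $T$.

We claim that $-(K_{W'}+F')$ is ample over $T$. In case (a) this is the definition of $W'\to T$. In case (b), $G'$ is ample over $T$, since it supports an effective divisor linearly equivalent to $F'$. There is $s>1-\epsilon$ with $K_{W'}+G'+sF'\equiv_T0$. The first property of $\epsilon$ shows that $(W',G'+F')$ is log canonical. The second, applied on $M$, then shows that $s\ge1$. This proves the claim.

Suppose that $\dim M\ge2$, and let $S$ be the normalization of a component of $F'$ dominating $T$. By adjunction, $K_S$ plus an effective divisor is anti-ample on the general fiber of $S\to T$, which has positive dimension. Then $S$ is uniruled by \cite{mm}, although it is birational to a component of $F$. Hence $M=\PP^1$ and $0<F'\cdot M<2$. So $W\dashrightarrow T\times\PP^1$ is birational, contrary to assumption.
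\end{proof}

We now show that the product case can be avoided over a rationally connected base. Let $X$ be a smooth projective RC variety of positive dimension. Call a very free curve $g:\PP^1\to X$ \emph{positive} if $D\cdot g>0$ for every nonzero pseudoeffective class $D\in N^1(X)_{\mathbb R}$.

\begin{lemma}\label{positive}
Positive curves exist. If a finite cover $X'\to X$, with $X'$ normal and irreducible, splits completely over a very general deformation of a positive curve, then it has degree one.
\end{lemma}

\begin{proof}
Rational curves span $N_1(X)_\Q$ \cite[IV.3.13]{kol96}. Any rational curve becomes very free after attaching suitable very free curves and smoothing \cite[II.7]{kol96}. So finitely many very free curves span $N_1(X)_\Q$. They have nonnegative degree on pseudoeffective classes. Moving them into a tree and smoothing gives a positive curve.

A general deformation of a positive curve meets every component of the branch divisor transversally at a general point. If the cover splits over it, there is no branch divisor. Now use purity and $\pi_1(X)=1$.
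\end{proof}

The next proof uses a theorem of Hanamura \cite[\S2]{han}: if $F$ is smooth, projective and not uniruled, then the scheme $\mathrm{Bir}(F)$ of birational self-maps has dimension at most $h^1(F,\calO_F)$.

\begin{prop}\label{product}
Let $\pi:W\to X$ be a surjective morphism of smooth projective RC varieties, whose general fiber is connected and not uniruled. Suppose that, for a very general deformation $g$ of a positive curve, $W_g=W\times_X\PP^1$ is birational over $\PP^1$ to a product. Then $\pi$ is birational.
\end{prop}

\begin{proof}
Let $F$ be a very general fiber, and let $X^0$ be the open set over which $\pi$ is smooth. The local system $R^1\pi_*\Q$ is constant over $g^{-1}(X^0)$. So the meridians of the divisors in $X\setminus X^0$ act trivially on it. These normally generate $\pi_1(X^0)$, so the local system is constant. By the invariant cycle theorem \cite[4.1.1]{del}, $H^1(F,\Q)$ is a quotient of $H^1(W,\Q)=0$. By Hanamura's theorem, every birational self-map of $F$ over an extension of $\CC$ is therefore defined over $\CC$.

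Two very general points of $X$ lie on a curve $g$, so the very general fiber of $\pi$ is birational to $F$. Graphs of such birational maps are parametrized by countably many varieties, and one of these dominates $X$. Taking a multisection, we find a Galois cover $X'\to X$, with group $\Gamma$, over which $W$ becomes birational to $F\times X'$. By the first paragraph, the descent datum is a homomorphism $\Gamma\to\mathrm{Bir}(F)$. After dividing by its kernel, we may assume that it is injective.

Let $\Gamma_g$ be the stabilizer of a component of $X'\times_X\PP^1$. Since $W_g$ is a product, $\Gamma_g\to\mathrm{Bir}(F)$ is a coboundary over the function field of this component. Birational self-maps of $F$ are constant, so $\Gamma_g=1$. Lemma \ref{positive} gives $\Gamma=1$. Thus $W$ dominates $F$, so $F$ is RC and is a point.
\end{proof}

\section{Test families and finite covers}
We consider two kinds of sequences $(a_n)$ of tuples from $\CC(t)$, and call them \emph{test families} over $k$.

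In the \emph{polynomial case}, $a_n$ is a polynomial of degree $n$ whose coefficients are algebraically independent over $k$. The field $k(t,a_n)$ is then $n$-independent.

In the \emph{comb case}, we start from a smooth projective $k$-variety $X$ with a morphism $t:X\to\PP^1$, whose generic fiber is RC of dimension $d\ge1$. Fix a very ample divisor $H$. Spreading out a positive curve of the geometric generic fiber gives an irreducible open subset $\mathcal G$ of the scheme of very free curves in the smooth fibers. We denote its members, and their class, by $g$. The evaluation map $U=\mathcal G\times\PP^1\to X$ is smooth. By Theorem \ref{ghs}(c) there is a section $\sigma$ of $X_\CC$ lying in no proper $k$-subvariety.

For large $n$, choose $n$ points of $U\times_X\sigma$ over distinct points of $\PP^1$, including a very general point of each irreducible component. They define a comb with handle $\sigma$ and $n$ teeth. As $T_X$ is globally generated on each component, the comb is an unobstructed stable map, and it deforms to sections of class $\sigma+ng$. Let $c$ be a generic section over $k$ in this component. It embeds $k(X)$ in $\CC(t)$, and we write the image as $k(t,a_n)$. Note that $H\cdot c\le hn$, where $h=H\cdot(\sigma+g)$.

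This section and the next are devoted to the following statement.

\begin{prop}\label{core}
Let $(a_n)$ be a test family over $k$, and let $r\ge0$ and $\eta>0$. There are $\delta\in(0,\frac12)$ and $n_0$ such that the following holds for $n\ge n_0$ and $\trdeg(k'/k)\le\delta n$. If $E\subset\CC(t)$ is a non-uniruled extension of $k'(t,a_n)$ of transcendence degree $r$, and $E$ is $\eta n$-independent over $k'$, then $E=k'(t,a_n)$.

In the polynomial case $\delta$ and $n_0$ depend only on $r$ and $\eta$.
\end{prop}

\begin{proof}[Proof in the polynomial case]
Choose a model $W$ of $E$ over $k'$ on which $a_n$ is a morphism $f:W\to\PP^1$. Let $F$ be a general fiber of $f$, and let $G$ be the sum of the components of $f^{-1}(\infty)$ on which $t$ is nonconstant. We may assume that $G+t^{-1}(\infty)$ has simple normal crossing support.

For $\eta n\ge r+1$, the general fiber of $t$ is RC by Lemma \ref{sections}(b). If it is birational, via $f$, to a product $T\times\PP^1$, then $T$ is a point and we are done. Otherwise Proposition \ref{gap}(b) applies to it, with $e=r+1$. Adding a small ample divisor and using Theorem \ref{wp}(a), we find that $K_{W/\PP^1}+G+(1-\epsilon)F$ is pseudoeffective. Since $F\cdot c=n$,
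$$-(K_{W/\PP^1}+G)\cdot c\le(1-\epsilon)n .$$

The section $c$ meets $G$ only over $t=\infty$. The general member of its $k'$-closure has the same contact orders there. So the tangent vectors to this closure are sections of
$$N^{\log}=\ker\big(c^*T_W(-\log G)\to T_{\PP^1}\big).$$
The displayed map is surjective by the normal crossing condition. Hence $N^{\log}$ has degree $-(K_{W/\PP^1}+G)\cdot c$. It is globally generated, because the closure sweeps out $W$. Therefore
$$n+1-\delta n\le\dim_{k'}c\le h^0(N^{\log})\le(1-\epsilon)n+r+1,$$
which is false for $\delta=\epsilon/2$ and large $n$.
\end{proof}

From now until Section 6 we are in the comb case.

\begin{lemma}\label{combs} \
\begin{enumerate}
\item[(a)] On $X$ we have $H^1(N(-n))=0$, and $k(t,a_n)$ is $(n-1)$-independent over $k$.
\item[(b)] The field $k(t,a_n)$ is algebraically closed in $\CC(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
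(a) Choose a smooth point $p_i$ of the comb on each tooth. The bundle $T_{X/\PP^1}$ is ample on the teeth and globally generated on the handle. So $T_{X/\PP^1}(-\sum p_i)$ has no $H^1$ on the comb, and semicontinuity gives the first claim. Thus all summands of $N$ have degree at least $n-1$.

Suppose that $c$ lies in a proper $k'$-subvariety. Then the tangent space to the $k'$-closure of $[c]$ maps to zero in some quotient line bundle of $N$. It therefore has codimension at least $n$ in $H^0(N)$, so $\trdeg(k'/k)\ge n$.

(b) Let $X'\to X$ be the normalization in a finite extension inside $\CC(t)$. The generic section lifts to $X'$. By properness of stable maps and finiteness of $X'\to X$, so does the comb. Let $\sigma'$ be the lift of its handle.

The scheme $U'=U\times_XX'$ is smooth over $X'$, so each of its components dominates $X'$. Moreover $\sigma'$ passes through the generic point of $X'$ over $k$, and $U\times_X\sigma=U'\times_{X'}\sigma'$. So our teeth include a $k$-generic point of every component of $U'$. It follows that a very general $g$ lifts through \emph{every} point of $X'$ above a very general point of $g$. By Lemma \ref{positive}, applied in a very general fiber of $t$, the cover has degree one.
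\end{proof}

Let $E$ be as in Proposition \ref{core}. By Lemma \ref{combs}(a), $k'(t,a_n)=k'(X)$. Let $W$ be a model of $E$ over $k'$ mapping to $X_{k'}$. On $X$ we have $\dim_kc=d-K_{X/\PP^1}\cdot c$. This number drops by at most $\delta n$ over $k'$, and does not drop on passing to $W$. So \eqref{dim} gives
\begin{equation}\label{cost}
\gamma:=K_{W/X}\cdot c\le\delta n+r .
\end{equation}
For large $n$, Lemma \ref{sections}(a) shows that on every model of $E$
\begin{equation}\label{free}
\text{all summands of $N$ have degree at least }\eta'n,\qquad \eta'=\frac{\eta}{2(d+r)} .
\end{equation}

\begin{proof}[Proof of Proposition \ref{core} for $r=0$]
Suppose that $E\ne k'(X)$. We may assume that there is no intermediate field. Let $X'\to X_{k'}$ be the normalization in $E$, and let $D$ be the part of its branch divisor on which $t$ is nonconstant. The geometric generic fiber of $X$ is simply connected and that of $X'$ is irreducible, so $D\ne0$.

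\emph{Case 1: some component of $D$ is not defined over $k$.} Spread out and resolve the cover. This gives a generically finite morphism $\phi:\calW\to X\times T$ of smooth projective $k$-varieties, with $k(T)\subset k'$, whose fiber $W=\calW\times_T\operatorname{Spec}k'$ is a model of $E$. Its ramification divisor has a component $\mathcal R_1$ which maps onto a divisor and dominates both $X$ and $T$.

Let $\Delta$ be the pullback of a general sufficiently ample divisor of $T$. The morphism $\phi$ is finite over the generic point of $\phi(\mathcal R_1)$. So the direct image of $\calO(K_{\calW/X}+\Delta)$ on $X$ generates this line bundle at the generic point of $\mathcal R_1$. Fix $\alpha\ge1$. By Theorem \ref{wp}(a), for some $\beta$ the divisor
$$\alpha\beta(K_{\calW/X}+\Delta)+\beta H+\Xi$$
has a section which does not vanish along $\mathcal R_1$. Here $\Xi$ is effective and lies over a $k$-subset of $X$ of codimension at least two, so $c$ does not meet it.

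Restrict to $W$. Let $R=K_{W/X}$ be the ramification divisor, and $R_1$ a component of $\mathcal R_1|_W$. The system $|\alpha\beta R+\beta H+\Xi|$ has one member containing $\alpha\beta R_1$ and another not containing $R_1$. After blowing up $W$, the moving part $P$ of the pencil they span is base point free, and
$$P\cdot H^{d-1}\cdot\Phi\ge\alpha\beta,\qquad P\cdot c\le\alpha\beta\delta n+\beta hn .$$
Put $Q=\beta^{-1}P+H+n\Phi$, and assume that $\delta\le1/\alpha$. Then $Q^{d+1}\ge\alpha n$ and $Q\cdot c\le(2h+2)n$. By Lemma \ref{sections}(c) and \eqref{free}, $\alpha\le(2h+2)^{d+1}/\eta'^{\,d}$. This is false for a suitable $\alpha$ depending only on $h,d,\eta$.

\emph{Case 2: $D$ is defined over $k$.} Let $\Gamma$ be the automorphism group of the cover over $\overline{k'(t)}$. Fundamental groups do not change under extension of algebraically closed fields, so this geometric cover comes from one over $\overline{k(t)}$. The absolute Galois group of $k'(t)$ surjects onto that of $k(t)$, so the latter fixes its isomorphism class.

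If $\Gamma=1$, the cover descends to $k(t)$, and its form over $k'(t)$ is unique. Then $c$ lifts to a nontrivial cover of $X$ defined over $k$, contradicting Lemma \ref{combs}(b).

If $\Gamma\ne1$, the quotient by $\Gamma$ is defined over $k'(t)$. As there is no intermediate field, the cover is geometrically Galois. So every divisor of $X'$ above $D$ is ramified. The section $c$ meets $D$ transversally in $D\cdot(\sigma+ng)\ge n$ points, at which $t|_D$ is smooth. Let $t_1,\dots,t_n$ be the values of $t$ at $n$ of them. Since $H^1(N(-n))=0$, these values move independently as $c$ deforms. Hence they are algebraically independent over $k$, and some $t_i$ is not in $k'$. Near $c(t_i)$ the branch divisor is then just the smooth divisor $D=\{u=0\}$. Each local branch of $X'$ has the form $y^j=u$ with $j\ge2$. An arc transversal to $D$ does not lift to such a branch, whereas $c$ lifts. This is a contradiction.
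\end{proof}

\section{Fibers of positive dimension}
The aim of this section is to show that the case $r\ge1$ of Proposition \ref{core} cannot occur. Suppose that $E$ is given. We may take $\delta$ small and $n$ large, in terms of $r,\eta$ and the test family. By the case $r=0$, the field $k'(X)$ is algebraically closed in $E$.

The section $c$ need not be generic over $k'$, so we first modify the base. By \eqref{cost}, applied to $k'(X)$ itself, every model $Y\to X_{k'}$ of $k'(X)$ satisfies $K_{Y/X}\cdot c\le\delta n$. Choose $Y$ for which this integer is largest. Then $c$ avoids every closed $k'$-subset of $Y$ of codimension two, since otherwise principalizing the ideal of this subset would increase $K_{Y/X}\cdot c$.

Let $\pi:W\to Y$ be a model of $E$. It has connected fibers. Replace $c$ by a generic deformation in $W$ over $k'$. This preserves intersection numbers, the bounds \eqref{cost} and \eqref{free}, and the avoidance property in $Y$.

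Let $w$ be a very general point of $c$. It is a generic point of $W$ over $k'$. Let $F$ be the fiber of $\pi$ through $w$. Choose an ample $\Q$-divisor $A$ with $A\cdot c\le1$, represented by a general boundary, and put
$$L=K_{W/Y}+A,\qquad \calE_\ell=\pi_*\calO(\ell L),\qquad \rho_\ell=\operatorname{rank}\calE_\ell=h^0(F,\ell L).$$
Throughout, $\ell$ tends to infinity through sufficiently divisible integers. Since $F$ is not uniruled, $K_F$ is pseudoeffective \cite{bdpp}. So $L|_F$ is big, and $\rho_\ell\sim v\ell^r$ with $v>0$. We will obtain incompatible bounds for the slope of $c^*\calE_\ell$.

\begin{lemma}\label{lower}
We have $\deg c^*\calE_\ell\ge(2^{-r-2}-o(1))\,n\ell\rho_\ell$.
\end{lemma}

\begin{proof}
Let $g\in\mathcal G$ be generic over $k'$. It lies in the locus where $Y\to X$ is an isomorphism, and avoids all $k'$-subsets of codimension two. As $U\to X$ is smooth, $W_g=W\times_Y\PP^1$ is smooth and connected, and $g^*\calE_\ell$ is the direct image of $\ell(K_{W_g/\PP^1}+A)$. By Theorem \ref{wp}(a), $g^*\calE_\ell$ is globally generated.

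The general fiber of $t:W\to\PP^1$ is RC by Lemma \ref{sections}(b). So $W_g$ is not a product, by Proposition \ref{product}. Proposition \ref{gap}(a) now shows that $L|_{W_g}$ minus a fiber is big. Multiplication by a section of a multiple of this divisor embeds $g^*\calE_{\ell/2}\otimes\calO(\ell/2)$ in $g^*\calE_\ell$. Both $g^*\calE_{\ell/2}$ and the cokernel have nonnegative degree, so
\begin{equation}\label{ong}
\det\calE_\ell\cdot g\ge\tfrac\ell2\,\rho_{\ell/2}=(2^{-r-1}-o(1))\,\ell\rho_\ell .
\end{equation}

We claim that $D'\cdot c\ge\frac n2\,D'\cdot g$ for every pseudoeffective divisor $D'$ on $Y$. We may assume that $D'$ is prime with $D'\cdot g>0$. It is then the strict transform of a divisor $D\subset X_{k'}$ on which $t$ is nonconstant. Since $g$ is positive, there is a constant $C_0$, depending only on $X,H,g$, such that
$$\mult_xD\le D\cdot\Phi\cdot H^{d-1}\le C_0\,D\cdot g\qquad\text{for all }x\in X .$$
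On a smooth variety, an effective $\Q$-divisor with all multiplicities at most one defines a canonical pair \cite[3.14]{kol97}. So the exceptional part of the pullback of $D$ is at most $C_0(D\cdot g)K_{Y/X}$. Hence
$$D'\cdot c\ge nD\cdot g-C_0(D\cdot g)\,\delta n,$$
which proves the claim when $\delta\le1/(2C_0)$.

The sheaf $\calE_\ell$ is locally free along $c$, and its determinant is pseudoeffective by Theorem \ref{wp}(a). The claim and \eqref{ong} give the lemma.
\end{proof}

The upper bound depends on a multiplicity estimate.

\begin{lemma}\label{mult}
There is an integer $\nu$, depending only on $r,\eta$ and the test family, such that every nonzero section of $\ell L|_F$ vanishes to order at most $\nu\ell$ at $w$.
\end{lemma}

\begin{proof}
Put $Q=K_W+A+(d+3)H+n\Phi$. By Theorem \ref{wp}(b), the direct image on $X$ of $\ell(K_W+A+(d+2)H)$ contains a trivial sheaf of rank $\rho_\ell$. Therefore
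\begin{equation}\label{many}
h^0(W,\ell Q)\ge\rho_\ell\,h^0(X,\ell(H+n\Phi))\ge(1-o(1))\,\rho_\ell\,\frac{n\ell^{d+1}}{d!}.
\end{equation}
Since $K_W\cdot c\le-2$, we have $Q\cdot c\le C_1n$ with $C_1=(d+3)h+1$. Fix an integer $\lambda\ge C_1/\eta'$ and put $j=\lambda\ell$. By \eqref{free}, the bundle $S^iN^\vee(\ell Q\cdot c)$ has no sections for $i>j$. So if $I$ is the ideal of $c$, the space $H^0(W,\ell Q)$ injects into the sections of the bundle
$$\mathcal P=t_*\big(\calO(\ell Q)\otimes\calO_W/I^{j+1}\big)$$
on $\PP^1$. Let $\mathcal P'\subset\mathcal P$ be the subsheaf which it generates. The graded pieces of $\mathcal P$ are the bundles $S^iN^\vee(\ell Q\cdot c)$. So all summands of $\mathcal P'$ have degree at most $C_1n\ell$, and
\begin{equation}\label{few}
h^0(W,\ell Q)\le(C_1n\ell+1)\operatorname{rank}\mathcal P' .
\end{equation}

Let $q_\ell$ be the dimension of the space of $j$-jets at $w$ of sections of $\ell L|_F$. We claim that
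\begin{equation}\label{rank}
\operatorname{rank}\mathcal P'\le\binom{j+d}{d}q_\ell .
\end{equation}
Indeed, the rank is the dimension of the space of $j$-jets at $w$, inside the fiber of $t$, of sections of $\ell Q$. Take local coordinates $(y,u)$ at $w$ on this fiber, with $y=(y_1,\dots,y_d)$ and $\pi(y,u)=y$. The divisors $Q$ and $L$ differ by a pullback from $Y$. As $w$ is generic, the $j$-jets in $u$ at $(y,0)$ of sections on the fibers of $\pi$ form a subbundle of rank $q_\ell$ of the bundle of all such jets. A section of $\ell Q$ defines a section of this subbundle, whose $j$-jet in $y$ determines the full $j$-jet at $w$. This proves \eqref{rank}.

Combining \eqref{many}, \eqref{few} and \eqref{rank}, we get
$$q_\ell/\rho_\ell\ge C_1^{-1}\lambda^{-d}-o(1).$$
Let $\nu=2rC_1\lambda^{d+1}$. Suppose that a nonzero $s\in H^0(F,\ell_0L)$ vanishes to order greater than $\nu\ell_0$ at $w$. Then every element of
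$$s^{\lambda\ell/(\nu\ell_0)}\cdot H^0\big(F,(1-\lambda/\nu)\ell L\big)\subset H^0(F,\ell L)$$
has zero $j$-jet. Hence
$$q_\ell/\rho_\ell\le1-(1-\lambda/\nu)^r+o(1)\le\tfrac12C_1^{-1}\lambda^{-d}+o(1),$$
a contradiction.
\end{proof}

\begin{lemma}\label{upper}
We have $\deg c^*\calE_\ell\le\big(1+(\nu+1)\gamma\big)\ell\rho_\ell$.
\end{lemma}

\begin{proof}
Let $\calF=\ker(T_W\to\pi^*T_Y)$. This is a subbundle outside codimension two, hence along the generic section $c$. As $T_W/\calF$ embeds in $\pi^*T_Y$ with full rank,
$$\deg c^*\calF^\vee\le K_{W/Y}\cdot c\le\gamma .$$
By bend-and-break, the map $\Sec(W)\times\PP^1\to\Sec(Y)\times W$ is generically finite onto its image on the component containing $c$. It is therefore generically an immersion. Thus no nonzero section of $c^*\calF$ vanishes at a general point. It follows that all summands of $c^*\calF^\vee$ have degree between $0$ and $\gamma$.

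Near $c$, let $J$ be the bundle of jets of order $\nu\ell$ of $\calO(\ell L)$ along the leaves of $\calF$. It is filtered by the bundles $S^i\calF^\vee(\ell L)$ with $i\le\nu\ell$. So every subsheaf of $c^*J$ has slope at most $\ell(\gamma+1)+\nu\ell\gamma$.

Taking jets along the leaves is linear over functions on $Y$, so it induces a map $\pi^*\calE_\ell\to J$. By Lemma \ref{mult}, this map is injective at $w$. Hence $c^*\calE_\ell$ is a subsheaf of $c^*J$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{core}]
Lemmas \ref{lower} and \ref{upper}, together with \eqref{cost}, give
$$2^{-r-2}n\le1+(\nu+1)(\delta n+r).$$
This fails for $\delta\le2^{-r-3}/(\nu+1)$ and large $n$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{zeroone} and \ref{converse} -- Reduction to non-uniruled extensions}
We first use Proposition \ref{core} to describe all small extensions of a test family. We then show that closed subfields can be enlarged by any RC extension, and finally transport witnesses.

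Let $K=\CC(B)$. We only consider constant fields $k$ containing a fixed finitely generated field of definition of the curve $B$, and we write $K_k=k(B)$.

\begin{defn}
A tuple $a$ from $K$ is \textbf{$m$-generic} over $k$ if, for every $w\in K^m$, there is $k'\supset k$, algebraically independent from $K_k(a)$ over $k$, such that $K_{k'}(a,w)/K_{k'}(a)$ is RC. A subfield $F\subset K$ is \textbf{$m$-closed} if every $F$-scheme of finite type and dimension at most $m$ which has a $K$-point has a pseudo-point.
\end{defn}

Being $m$-generic depends only on the field $K_k(a)$.

\begin{lemma}\label{closed}
If $a$ is $(m+1)$-generic over $k$, then $K_k(a)$ is $m$-closed.
\end{lemma}

\begin{proof}
The residue field of a $K$-point of a scheme of dimension at most $m$ is generated by $m+1$ elements. So the scheme has a pseudo-point over $K_{k'}(a)$, which is the fraction field of $K_k(a)\otimes_kk'$. Spread this out over a $k$-variety and specialize to a general $k$-point. Rational connectedness is preserved in smooth projective families, so we get a pseudo-point over $K_k(a)$.
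\end{proof}

\begin{prop}\label{generic}
Let $m\ge1$.
\begin{enumerate}
\item[(a)] Let $s\in K_k$ be nonconstant, and let $p$ be a polynomial of degree $n$ with coefficients algebraically independent over $k$. If $n$ is large in terms of $m$ and $[K:\CC(s)]$, then $p(s)$ is $m$-generic over $k$.
\item[(b)] Every RC extension of $K_k$ is isomorphic over $K_k$ to $K_k(a)$ for some $m$-generic tuple $a$.
\end{enumerate}
\end{prop}

\begin{proof}
First let $K=\CC(t)$. We show that a test family $a_n$ is $m$-generic for large $n$. Put $\delta_{m+1}=\frac12$. Going down, choose $\delta_i\in(0,\delta_{i+1}/2]$ so that Proposition \ref{core} holds with $\delta=\delta_i$ and $\eta=\delta_{i+1}/2$, for all $r\le m$.

Given $w\in K^m$, let $e_i$ be the minimum of
$$\trdeg\big(k'(t,a_n,w)/k'(t,a_n)\big)$$
over all $k'$ with $\trdeg(k'/k)\le\delta_in$. All these $k'$ are algebraically independent from $k(t,a_n)$. Since $m\ge e_0\ge\dots\ge e_{m+1}\ge0$, we have $e_i=e_{i+1}$ for some $i$. Choose $k'$ attaining $e_i$. Then $k'(t,a_n,w)$ is $\frac12\delta_{i+1}n$-independent over $k'$. By Theorem \ref{ghs}(b), it is RC over a non-uniruled extension $E$ of $k'(t,a_n)$. Proposition \ref{core} gives $E=k'(t,a_n)$, as required.

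This proves (a) for $s=t$, and (b) for nontrivial extensions of $k(t)$. For the trivial extension, take $k'$ containing the coefficients of $w$.

In general, a basis of $K_k$ over $k(s)$ identifies $w\in K^m$ with a tuple $w^\flat$ from $\CC(s)$ of length $m'=m[K:\CC(s)]$. If $k'(s,a,w^\flat)/k'(s,a)$ is RC, then so is its algebraic base change $K_{k'}(a,w^\flat)/K_{k'}(a)$, which contains $w$. Thus a tuple which is $m'$-generic in $\CC(s)$ is $m$-generic in $K$. This proves (a).

For (b), let $X$ be an affine RC variety over $K_k$. Its Weil restriction to $k(s)$ is RC, so it has a $\CC(s)$-point $a^\flat$ which lies over the generic point and is $m'$-generic. Let $a\in X(K)$ be the corresponding point. Geometrically, $a^\flat\mapsto a$ is the projection from a product of RC varieties to a factor. So $K_k(a^\flat)/K_k(a)$ is RC, and $a$ is $m$-generic by Theorem \ref{ghs}(a).
\end{proof}

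\begin{proof}[Proof of Theorem \ref{converse}]
Choose $k$ so that $f$ and the open set are defined over $K_k$, and let $m=\dim V$. By Proposition \ref{generic}(b) and Lemma \ref{closed}, there is a point $a\in X(K)$ which embeds $K_k(X)$ as an $m$-closed subfield. It lies in the open set, so $V_a(K)\ne\emptyset$. Hence the generic fiber has a pseudo-point, and the closure of its image is the required subvariety.
\end{proof}

\begin{prop}\label{extend}
Let $F\subset K$ be countable and $m$-closed, and let $Z$ be an RC variety over $F$. Then $F(Z)$ has an $F$-embedding in $K$ with $m$-closed image.
\end{prop}

\begin{proof}
Choose $k_1$ with $F\subset K_1:=K_{k_1}$. By Proposition \ref{generic}(b) and Lemma \ref{closed}, we can embed $K_1(Z)$ in $K$ over $K_1$ as an $m$-closed subfield. We show that its subfield $F(Z)$ is also $m$-closed.

Let $V$ be an $F(Z)$-scheme of dimension at most $m$ with a $K$-point. Then $V$ has a point with values in an RC extension of $K_1(Z)$. Let $E_1$ be the residue field of the underlying point of $V$. Choose $F(Z)\subset E\subset E_1$ as in Theorem \ref{ghs}(b), and let $V'$ be a model of $E$ over $F(Z)$. After shrinking $V'$, there are morphisms $V\leftarrow V_1\to V'$ such that all fibers of the second are RC.

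The compositum $EK_1(Z)$ is RC over $K_1(Z)$. It is the function field of a subvariety of $V'_{K_1(Z)}$ which dominates $V'$. Since $V'$ is not uniruled, this subvariety is a point, so $E\subset K_1(Z)$. By Lemma \ref{rigid}, $E\subset F_1(Z)$ for a subfield $F_1=F(S)$ of $K_1$, with $\dim S\le m$.

We thus have a rational map $S\times_FZ\dashrightarrow V'$. After shrinking $S$, it is defined at the generic point of $\{y\}\times Z$ for every point $y$ of $S$. The inclusion $F_1\subset K$ is a $K$-point of $S$. As $F$ is $m$-closed, $S$ has a point in an RC extension $F_2$ of $F$. Then $V'$ has a point in $F_2(Z)$, which is an RC extension of $F(Z)$. The function field of the fiber of $V_1$ over this point gives a pseudo-point of $V$.
\end{proof}

\begin{prop}\label{transfer}
Let $\varphi(x)$ be the formula $\exists z_1\dots z_m\,\forall w_1\dots w_m\,\theta(x,z,w)$, with $\theta$ quantifier free. Suppose that its parameters lie in $K_k$, where $k$ has infinite transcendence degree over $\Q$. If $a,a'\in K\setminus K_k$ are $(m+1)$-generic over $k$, then $\varphi(a)$ holds in $K$ if and only if $\varphi(a')$ does.
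\end{prop}

\begin{proof}
Both elements are transcendental over $K_k$. Suppose that $\varphi(a)$ holds, with witness $z$. Choose $k'\supset k$ such that $a$ is transcendental over $K_{k'}$ and $E=K_{k'}(a,z)$ is RC over $K_{k'}(a)$. The constructible set $V\subset\mathbb A^m_E$ defined by $\neg\theta(a,z,w)$ has no $K$-point. By Theorem \ref{ghs}(c), it has no pseudo-point.

The fields $k'$ and $k$ are countable, algebraically closed and of infinite transcendence degree. So there is an isomorphism $k'\to k$ fixing a finitely generated field of definition of $B$ and of the parameters. Extend it to an isomorphism $K_{k'}(a)\to K_k(a')$ which fixes the parameters and sends $a$ to $a'$.

The field $K_k(a')$ is $m$-closed by Lemma \ref{closed}. By Proposition \ref{extend}, the isomorphism extends to an embedding $\tau:E\to K$ with $m$-closed image. The set defined by $\neg\theta(a',\tau(z),w)$ is the transform of $V$ by $\tau$. It has no pseudo-point over $\tau(E)$, and hence no $K$-point. So $\tau(z)$ is a witness for $\varphi(a')$. The converse follows by symmetry.
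\end{proof}

\begin{proof}[Proof of Theorem \ref{zeroone}]
Write $D$ as a Boolean combination of sets defined by formulas as in Proposition \ref{transfer}, with a common $m$. For each $s$, let $n_0$ be the bound of Proposition \ref{generic}(a) for $m+1$.

Take two triples $(s,n,\psi)$ and $(s',n',\psi')$ as in the statement, possibly equal. Choose $k$ of infinite transcendence degree over which both triples and the parameters are defined. If the coefficients of $p$ are algebraically independent over $k$, then $\psi(p(s))$ generates $K_k(p(s))$, so it is $(m+1)$-generic. The same holds for $\psi'(p'(s'))$. By Proposition \ref{transfer}, one of these elements lies in $D$ if and only if the other does.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R\ne\CC$ be a $\CC$-subalgebra with such a definition, and choose a nonconstant $s\in R$. Then $R$ contains every $p(s)$, so Theorem \ref{zeroone} holds for $R$ itself and not for its complement. Given $u\in K$, apply it with $\psi(x)=x+u$. We get $p(s)+u\in R$ for some $p$, and so $u\in R$. Thus $R=K$.

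Finally, let $\calO$ be a valuation ring with such a definition, with parameters in $K_k$. It is stable under $\mathrm{Aut}(\CC/k)$, which is transitive on $\CC\setminus k$. For $b\in\CC\setminus k$, the ring $\calO$ contains $b$ or $b^{-1}$. Hence it contains $\CC\setminus k$, and therefore $\CC$. Its fraction field is $K$, so $\calO\neq\CC$, and $\calO=K$ by the first part.
\end{proof}

\begin{thebibliography}{GHMS05}

\bibitem[BCHM10]{bchm} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BM16]{bm} F. Bogomolov and M. McQuillan, \emph{Rational curves on foliated varieties}, in Foliation Theory in Algebraic Geometry, Springer, 2016.

\bibitem[BDPP13]{bdpp} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

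\bibitem[Cam04]{cam} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).

\bibitem[CFTY26]{cfty} G. Conant, J. Freitag, C. Terry and J. Ye, \emph{Progress on the stable fields conjecture}, arXiv:2611.31356.

\bibitem[Deb01]{deb} O. Debarre, \emph{Higher-Dimensional Algebraic Geometry}, Springer, 2001.

\bibitem[Del71]{del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[DHP13]{dhp} J.-P. Demailly, C. Hacon and M. P\u{a}un, \emph{Extension theorems, non-vanishing and the existence of good minimal models}, Acta Math. 210 (2013).

\bibitem[DF26]{df} S. Dembner and C. Franklin, \emph{$\CC(t)$ has the strict order property}, arXiv:2611.30227.

\bibitem[Den78]{den} J. Denef, \emph{The Diophantine problem for polynomial rings and fields of rational functions}, Trans. Amer. Math. Soc. 242 (1978).

\bibitem[Fuj17]{fuj} O. Fujino, \emph{Notes on the weak positivity theorems}, Adv. Stud. Pure Math. 75 (2017).

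\bibitem[GHMS05]{ghms} T. Graber, J. Harris, B. Mazur and J. Starr, \emph{Rational connectivity and sections of families over curves}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem[GHS03]{ghs} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[HMX14]{hmx} C. Hacon, J. McKernan and C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).

\bibitem[Han88]{han} M. Hanamura, \emph{Structure of birational automorphism groups, I: non-uniruled varieties}, Invent. Math. 93 (1988).

\bibitem[Koe16]{koe} J. Koenigsmann, \emph{Defining $\Z$ in $\Q$}, Ann. of Math. 183 (2016).

\bibitem[Kol96]{kol96} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem[Kol97]{kol97} J. Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. 62, Part 1 (1997).

\bibitem[Kol00]{kol00} J. Koll\'ar, \emph{Fundamental groups of rationally connected varieties}, Michigan Math. J. 48 (2000).

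\bibitem[Kol08]{kol08} J. Koll\'ar, \emph{Diophantine subsets of function fields of curves}, Algebra Number Theory 2 (2008).

\bibitem[LRT23]{lrt} B. Lehmann, E. Riedl and S. Tanimoto, \emph{Non-free sections of Fano fibrations}, preprint, 2023.

\bibitem[MM86]{mm} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).

\bibitem[Poo09]{poo} B. Poonen, \emph{Characterizing integers among rational numbers with a universal-existential formula}, Amer. J. Math. 131 (2009).

\bibitem[PS14]{ps} M. Popa and C. Schnell, \emph{On direct images of pluricanonical bundles}, Algebra Number Theory 8 (2014).

\bibitem[Rob49]{rob} J. Robinson, \emph{Definability and decision problems in arithmetic}, J. Symbolic Logic 14 (1949).

\bibitem[Rum80]{rum} R. Rumely, \emph{Undecidability and definability for the theory of global fields}, Trans. Amer. Math. Soc. 262 (1980).

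\bibitem[Sca25]{sca} T. Scanlon, \emph{Decidability of some complicated structures definable in $\CC(t)$}, arXiv:2508.17485.

\bibitem[SS88]{ss} S. Shelah and J. Spencer, \emph{Zero-one laws for sparse random graphs}, J. Amer. Math. Soc. 1 (1988).

\bibitem[Vie83]{vie} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983).

\end{thebibliography}
\end{document}
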